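\documentclass[pra,aps,onecolumn,amsmath,amssymb]{revtex4-1}
\usepackage{amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\1}{\mathbf 1}
\newcommand{\Ei}{E_{\rm Ind}}
\newcommand{\cD}{c_{\rm D}}
\newcommand{\cT}{c_{\rm TF}}
\newcommand{\kF}{k_{\rm F}}
\newcommand{\cE}{\mathcal E}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Lieb-Oxford inequality for fermions with the Dirac constant and optimal kinetic correction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for electrons the constant $1.4508$ in the gradient-corrected Lieb-Oxford inequality of Lewin and Lieb can be replaced by Dirac's exchange constant $0.7386$. The price is one more local term, which compares the kinetic energy density with its Thomas-Fermi value and vanishes for a Fermi sea. The inequality holds for all correlated states, and the weight of the new term is of optimal order. We also determine the best leading constant for every positive weight. It is given by the energy of the quantum electron gas and interpolates between the values of Wigner and Dirac.
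\end{abstract}

\maketitle

\section{Introduction and main results}

Lower bounds on the indirect Coulomb energy are among the few exact constraints available for the construction of density functionals. They are most useful when they involve only the local quantities that such functionals use: the density, its gradient and the kinetic energy density.

Consider a pure or mixed state $\Gamma$ of $N$ fermions in $\R^3$ with $q$ spin states and finite kinetic energy. Let $\gamma=\sum_j\gamma_j|u_j\rangle\langle u_j|$ be its one-particle density matrix, so that $0\le\gamma\le1$. Its density and kinetic energy density are $\rho=\sum_j\gamma_j|u_j|^2$ and $\tau=\sum_j\gamma_j|\nabla u_j|^2$. The indirect energy is
\begin{equation}
\Ei=\frac12\iint\frac{\rho^{(2)}(x,y)-\rho(x)\rho(y)}{|x-y|}\,dx\,dy,
\end{equation}
where the pair density $\rho^{(2)}$ has integral $N(N-1)$. We write
\begin{equation}
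I=\int\rho^{4/3},\qquad G=\int|\nabla\rho^{1/3}|^2 .
\end{equation}
The Lieb-Oxford inequality~\cite{LO} is
\begin{equation}
\Ei\ge-1.68\,I .\label{LO}
\end{equation}
Following Benguria, Bley and Loss~\cite{BBL}, Lewin and Lieb~\cite{LL} lowered the constant with the help of a local gradient term. One of their two bounds reads
\begin{equation}
\Ei\ge-(1.4508+\alpha)\,I-\frac{0.2097}{\alpha^2}\,G,\qquad\alpha>0.\label{LL}
\end{equation}
The constant in~\eqref{LO} was later reduced to $1.58$~\cite{LLS22}, and recently P\'alsson~\cite{Pal} brought it just below the constant $(3/5)(9\pi/2)^{1/3}\simeq1.4508$ of~\eqref{LL}, with no gradient term. Little room is left in this direction. The Wigner crystal shows that the constant cannot be below $1.4442$, even for slowly varying densities~\cite{CP,LLS19}.

None of these bounds uses the Pauli principle. Fermions can imitate a Wigner crystal only if their kinetic energy is far above that of a Fermi sea. The Fermi sea has $\tau=\cT\rho^{5/3}$ and $\Ei=-\cD I$, with
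$$\cT=\frac35\Big(\frac{6\pi^2}q\Big)^{2/3},\qquad \cD=\frac34\Big(\frac6{\pi q}\Big)^{1/3},$$
and Dirac's constant $\cD$ is only $0.7386$ for $q=2$. Lieb asked for a bound that reconciles $\cD$ with~\eqref{LO} by means of $\tau$~\cite{BD}, and a fermionic improvement of~\eqref{LL} was posed as an open problem in~\cite{LL}. The correlation estimates of Bach~\cite{Bach} and of Graf and Solovej~\cite{GS} do produce an exchange term, but their errors measure the distance from $\gamma$ to a projection and are not local.

We answer this question, up to gradient corrections, in terms of the local quantity
\begin{equation}
K=\int_{\{\rho>0\}}\frac{\tau(x)-\cT\rho(x)^{5/3}}{\rho(x)^{1/3}}\,dx .
\end{equation}
Like $\Ei$, $I$ and $G$, it scales as an inverse length.

\begin{theorem}[Lieb-Oxford inequality with the Dirac constant]\label{T1}
There is a constant $C$, depending only on $q$, such that every fermionic state satisfies
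\begin{equation}
\Ei\ge-(\cD+\alpha)\int\rho^{4/3}-\kappa\int\frac{\tau-\cT\rho^{5/3}}{\rho^{1/3}}-\frac{C\kappa^2}{\alpha}\int|\nabla\rho^{1/3}|^2\label{main}
\end{equation}
for all $0<\alpha\le1/2$ and $\kappa\ge C\alpha^{-1}\log(1/\alpha)$. Moreover, $\delta=K/I+C\sqrt{G/I}$ is positive and
\begin{equation}
\Ei\ge-\Big(\cD+C\sqrt{\delta\log(2+1/\delta)}\Big)\int\rho^{4/3}.\label{main2}
\end{equation}
\end{theorem}

It is natural to ask for the best leading constant when the weight $\kappa$ is prescribed, whether large or small. Let $e(\kappa)$ be the ground state energy per unit volume of the uniform electron gas at density one, with kinetic energy operator $-\kappa\Delta$~\cite{LLS18,LLS20}. We put
\begin{equation}
c(\kappa)=\kappa\cT-e(\kappa).
\end{equation}

\begin{theorem}[Optimal constant for every weight]\label{T2}
For all $\kappa,\alpha>0$ there is a constant $C=C(q,\kappa,\alpha)$ such that every fermionic state satisfies
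\begin{equation}
\Ei\ge-\big(c(\kappa)+\alpha\big)I-\kappa K-CG.\label{sharp}
\end{equation}
If $c(\kappa)+\alpha$ is replaced by a number smaller than $c(\kappa)$, then no value of $C$ makes the inequality true for all $N$ and all states.
\end{theorem}

By~\cite[Thm.~5.1]{LLS18}, the function $c$ is convex and tends to $\cD$ as $\kappa\to\infty$. As $\kappa\to0$ it tends to the constant of the classical electron gas, which lies between $1.4442$ and $1.4508$~\cite{LN,CP,LLS19}. Hence $c$ is non-increasing, and for every $\kappa>0$ it is strictly below the classical constant.

Csirik~\cite{Cs} proved that $e(\kappa)$ equals the Jellium energy. Chen, Ma and Zhao~\cite{CMZ} proved the Gell-Mann--Brueckner formula for Jellium with $q=2$: the correlation energy per electron is $\pi^{-2}(1-\log2)\log r_s+O(1)$ Hartree as $r_s\to0$. The density $3/(4\pi r_s^3)$ in atomic units corresponds to $(2\kappa)^3$, and therefore
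\begin{equation}
c(\kappa)=\cD+\frac{1-\log2}{2\pi^2}\,\frac{\log\kappa}{\kappa}+O(\kappa^{-1}),\qquad q=2.\label{GMB}
\end{equation}
Thus the condition on $\kappa$ in Theorem~\ref{T1} is of optimal order for electrons, including the logarithm. If the coefficient of $G$ is left free, the threshold is asymptotic to $(1-\log 2)(2\pi^2\alpha)^{-1}\log(1/\alpha)$. The papers~\cite{Cs,CMZ} are used only for this remark.

Our results do not lower the best constant in~\eqref{LO}, and we have not computed the constants $C$. We do not claim that the coefficient of $G$ is optimal, nor do we know whether $\alpha=0$ is allowed in~\eqref{sharp}. Removing $G$ from~\eqref{main} would imply $K\ge0$ for all states. This is a weighted Lieb-Thirring inequality with the semiclassical constant, which we have not proved.

Theorem~\ref{T1} is proved directly in Section~\ref{S2} and Appendix~\ref{A}. Theorem~\ref{T2} is proved in Section~\ref{S3}. Its starting point is the local density approximation of Lewin, Lieb and Seiringer~\cite{LLS20}, whose error terms are not scale invariant and involve higher powers of the gradient.

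\section{Proof of the inequality with the Dirac constant}\label{S2}

We may assume $K<\infty$. Then $G<\infty$, because $|\nabla\sqrt\rho|^2\le\tau$~\cite{HO}. We fix $0<\alpha\le1/4$ and $0<\eps\le1$, and write $L=\log(1/\alpha)$. In this section $C$ depends only on $q$.

We first localize on the level sets of the Fermi momentum $\kF=(6\pi^2\rho/q)^{1/3}$, as Seiringer and Solovej~\cite{SS} did for the kinetic energy. Let $\varphi\ge0$ be smooth, even and supported in $[-1,1]$, with $\int\varphi^2=1$. For $k>0$ set
$$\chi_k=\eps^{-1/2}\varphi\big(\eps^{-1}\log(\kF/k)\big),\qquad \theta_k=\1\big(|\log(\kF/k)|\le2\eps\big),\qquad\gamma_k=\chi_k\gamma\chi_k ,$$
with $\chi_k=\theta_k=0$ where $\rho=0$. For $|s|\le4$ and $\rho>0$ we have
\begin{equation}
\int_0^\infty k^s\chi_k^2\,\frac{dk}k=\mu_s\kF^s,\qquad \mu_s=\int\varphi(t)^2\cosh(s\eps t)\,dt=1+O(\eps^2),\label{mom}
\end{equation}
and $\mu_0=1$.

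Let $a_{p\sigma}$ annihilate the orbital $(2\pi)^{-3/2}\chi_k(x)e^{ip\cdot x}$ with spin $\sigma$. The momentum distribution $n_k(p)=\sum_\sigma\langle a^*_{p\sigma}a_{p\sigma}\rangle$ of $\gamma_k$ obeys the Pauli bound
$$0\le n_k(p)\le\nu_k:=\frac q{(2\pi)^3}\int\chi_k^2 .$$
We measure its deviation from a Fermi sea by
$$d_k(p)=\big|n_k(p)-\nu_k\1(|p|\le k)\big|,\qquad X_k=\int|p^2-k^2|\,d_k(p)\,dp,\qquad X=\int_0^\infty\frac{X_k}k\,\frac{dk}k .$$

Next we split the Coulomb potential into frequencies $\lambda\in2^{\mathbb Z}$. Let $\zeta$ be real, smooth, radial and supported in $\{1/2\le|\xi|\le2\}$, with $\sum_\lambda\zeta(\xi/\lambda)^2=1$ for $\xi\ne0$. Define
$$f_\lambda(x)=\int\frac{\sqrt{4\pi}\,\zeta(\xi/\lambda)}{|\xi|}\,e^{i\xi\cdot x}\frac{d\xi}{(2\pi)^3},\qquad f_{\lambda,z}=f_\lambda(\cdot-z),\qquad w_\lambda(\xi)=\frac{\zeta(\xi/\lambda)^2}{2\pi^2|\xi|^2}.$$
Then $f_\lambda=\lambda^2f_1(\lambda\,\cdot)$ is a Schwartz function, and $\int f_\lambda^2=\int w_\lambda$ is proportional to $\lambda$. To each pair $(k,\lambda)$ we attach
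$$\Lambda=k\max\Big(1,\frac\lambda{8k}\Big)^{3/5},\qquad P(p)=\1(|p|\le\Lambda)=1-Q(p),\qquad \eta=\frac{\alpha k^2}{2\lambda^2}\Big(\frac1L+\min\Big(1,\frac\lambda k\Big)^{1/2}\Big).$$
Note that $\eta\le1$ when $\lambda\ge\sqrt\alpha\,k$. We also view $P$ and $Q$ as Fourier multipliers, and we define the pair operator
$$\beta(\xi)=\sum_\sigma\int P(p)Q(p+\xi)\,a^*_{p\sigma}a_{p+\xi,\sigma}\,dp .$$
Finally, $\|A\|_\Gamma^2=\langle A^*A\rangle-|\langle A\rangle|^2$ defines a Hilbertian seminorm on operators. It is at most $\langle A^*A\rangle$, and it does not change when a constant is added to $A$.

The proof rests on the following inequality, which is derived in Appendix~\ref{A}:
\begin{equation}
2\Ei\ge\int_0^\infty\big({\rm Main}(k)-{\rm Corr}_1(k)-{\rm Corr}_2(k)\big)\frac{dk}k .\label{start}
\end{equation}
Here ${\rm Main}(k)=\sum_\lambda\int m_\lambda(p)\,n_k(p)\,dp$, with
$$m_\lambda(p)=\int w_\lambda(\xi)\Big\{\1(\lambda\ge\sqrt\alpha\,k)\big[(1-\eta)P(p)Q(p+\xi)-2Q(p)P(p+\xi)\big]-1\Big\}d\xi ,$$
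and the two corrections are
\begin{align*}
{\rm Corr}_1(k)&=\sum_{\lambda\ge\sqrt\alpha\,k}\int\big(1-\theta_k(z)\big)\,\Big|\Tr\big([[P,f_{\lambda,z}],f_{\lambda,z}]\,\gamma_k\big)\Big|\,dz,\\
{\rm Corr}_2(k)&=C\eps\sum_{\lambda\ge\sqrt\alpha\,k}\frac1\eta\int w_\lambda(\xi)\,\|\beta(\xi)\|_\Gamma^2\,d\xi .
\end{align*}
When estimating these three terms we choose the unit of length so that $k=1$, and we drop the index $k$ from $\chi$, $n$, $\nu$ and $d$. Then $\lambda$ runs over some geometric sequence of ratio $2$.

\subsection{Bound on $X$ in terms of $\tau(x)$}

Since $n_k-\nu_k\1(|p|\le k)$ has the sign of $p^2-k^2$, we have
$$X_k=\int\Big(\chi_k^2\tau+\chi_k\nabla\chi_k\cdot\nabla\rho+\rho|\nabla\chi_k|^2-k^2\chi_k^2\rho+\frac{qk^5}{15\pi^2}\chi_k^2\Big)dx .$$
We integrate against $k^{-2}dk$. The two terms containing $\nabla\chi_k$ give at most $C\eps^{-2}G$. For the others we use~\eqref{mom} and $\mu_{-1}=\mu_1$, and find
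$$X\le\mu_1\int\Big(\frac\tau\kF-\frac35\kF\rho\Big)+\frac25(\mu_4-\mu_1)\int\kF\rho+C\eps^{-2}G .$$
The first integral is a positive multiple of $K$. Hence
\begin{equation}
0\le X/C\le K+C\eps^2I+C\eps^{-2}G .\label{X}
\end{equation}

\subsection{Bound on the main term in terms of $\rho(x)^{4/3}$ and $X$}

If $\lambda>8$ and $|p|\le\Lambda$, then $|p+\xi|\ge3\Lambda$ on the support of $w_\lambda$. In this case $m_\lambda(p)=-\eta\int w_\lambda=O(1/\lambda)$. In all other cases $\lambda\le8\max(1,|p|^{5/3})$, and we use $|m_\lambda|\le C\lambda$. Therefore
\begin{equation}
\sum_\lambda|m_\lambda(p)|\le C(1+|p|^{5/3}).\label{msum}
\end{equation}
Outside the shell $\big||p|-1\big|\le\alpha$, the right side is at most $C|p^2-1|/\alpha$. Inside it we use $d\le\nu$. Replacing $n$ by $\nu\1(|p|\le1)$ in the main term thus costs at most $C\alpha\nu+CX_k/\alpha$.

For $|p|\le1$ we have
$$\sum_\lambda m_\lambda(p)=-\int_{|p+\xi|\le1}\frac{d\xi}{2\pi^2|\xi|^2}-\sum_\lambda\tilde\eta\int w_\lambda(\xi)\,Q(p+\xi)\,d\xi ,$$
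where $\tilde\eta=1$ for $\lambda<\sqrt\alpha$ and $\tilde\eta=\eta$ otherwise. The first term integrates to $-2$ over the unit ball, because $\iint_{|p|,|p'|\le1}|p-p'|^{-2}=4\pi^2$. The integral of the second one is at most
$$C\sum_\lambda\tilde\eta\min(\lambda^2,\lambda)\le C\sum_{\lambda<\sqrt\alpha}\lambda^2+C\alpha\sum_{\sqrt\alpha\le\lambda\le1}\Big(\frac1L+\sqrt\lambda\Big)+C\sum_{\lambda>1}\frac\alpha\lambda\le C\alpha$$
in absolute value. Restoring $k$, we obtain
\begin{equation}
{\rm Main}(k)\ge-(2+C\alpha)\,\nu_kk^4-\frac C\alpha\frac{X_k}k .\label{M}
\end{equation}
Dirac's constant now appears, since by~\eqref{mom}
\begin{equation}
\int_0^\infty\nu_kk^4\,\frac{dk}k=\mu_4\frac q{(2\pi)^3}\int\kF^4=\mu_4\,\cD I .\label{Dirac}
\end{equation}

\subsection{Bound on ${\rm Corr}_1$ in terms of $|\nabla\rho^{1/3}(x)|^2$}

The kernel of $[[P,f],f]$ is $\check P(x-y)(f(x)-f(y))^2$, where $\|\check P\|_2^2=C\Lambda^3$. Since $\gamma^2\le\gamma$, we have $\int|\gamma(x,y)|^2dy\le\rho(x)$. On the set $\{\chi\ne0\}$ we have $\rho\le C$ and $\chi^2\le C/\eps$. Using $(f(x)-f(y))^2\le2f(x)^2+2f(y)^2$ and Schwarz's inequality, we get
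$$\big|\Tr([[P,f],f]\gamma_k)\big|\le\frac{C\Lambda^{3/2}}\eps\int_{\{\chi\ne0\}}f(x)^2\,dx .$$

Let $\phi_k=\phi(\eps^{-1}\log(\kF/k))$, where $\phi$ is a fixed smooth function equal to $1$ on $[-1,1]$ and to $0$ outside $[-2,2]$. If $\chi(x)\ne0$ and $\theta_k(z)=0$, then $\phi_k(x)-\phi_k(z)=1$. The inequality $\|\phi_k(\cdot+h)-\phi_k\|_2\le|h|\,\|\nabla\phi_k\|_2$ therefore gives
$$\int dz\,(1-\theta_k(z))\int_{\{\chi\ne0\}}f_{\lambda,z}^2\le\|\nabla\phi_k\|_2^2\int|h|^2f_\lambda(h)^2\,dh=\frac C\lambda\|\nabla\phi_k\|_2^2 .$$
We have $\sum_{\lambda\ge\sqrt\alpha}\Lambda^{3/2}/\lambda\le C/\sqrt\alpha$, because $\Lambda^{3/2}\le\lambda^{9/10}$ for $\lambda\ge1$. Restoring $k$ and integrating, we find
\begin{equation}
\int_0^\infty{\rm Corr}_1(k)\frac{dk}k\le\frac C{\eps\sqrt\alpha}\int_0^\infty k^2\|\nabla\phi_k\|_2^2\,\frac{dk}k\le\frac{C}{\eps^2\sqrt\alpha}\,G .\label{C1}
\end{equation}

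\subsection{Bound on ${\rm Corr}_2$ in terms of $X$}

Pair operators were controlled by the excess kinetic energy in~\cite{HPR}, and split into patches of the Fermi surface in~\cite{BNPSS}, in both cases on a fixed torus. We need an estimate that is uniform in the volume. Put
$$y_\lambda=\int_{\lambda/2\le|\xi|\le2\lambda}\|\beta(\xi)\|_\Gamma^2\,d\xi,\qquad\text{so that}\qquad {\rm Corr}_2\le\frac{C\eps}\alpha\sum_{\lambda\ge\sqrt\alpha}\min\big(L,1+\lambda^{-1/2}\big)\,y_\lambda .$$
For bounded sets $S,S'$, let $\beta_{S,S'}$ be defined like $\beta$, with $\1_S(p)\1_{S'}(p+\xi)$ in place of $P(p)Q(p+\xi)$.

\begin{lemma}[Pair operators]\label{pair}
We have
$$\int\|\beta_{S,S'}(\xi)\|_\Gamma^2\,d\xi\le\frac C\eps\min\Big(|S|\int_{S'}n,\ |S'|\int_S(\nu-n)\Big).$$
\end{lemma}

\begin{proof}
Let $\psi_{S\sigma}(x)=(2\pi)^{-3/2}\int_Se^{ip\cdot x}a_{p\sigma}\,dp$. By Plancherel's formula, the left side equals
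$$(2\pi)^3\int\Big\|\sum_\sigma\psi_{S\sigma}(x)^*\psi_{S'\sigma}(x)\Big\|_\Gamma^2dx .$$
The operator $\psi_{S\sigma}(x)$ annihilates an orbital of squared norm at most $(2\pi)^{-3}|S|\,\|\chi\|_\infty^2$. Its squared operator norm is therefore at most $C|S|/\eps$. Together with $\sum_\sigma\int\langle\psi_{S'\sigma}^*\psi_{S'\sigma}\rangle\,dx=\int_{S'}n$, this proves the first bound.

Anticommuting the two factors produces a constant, which the seminorm ignores. The second bound then follows in the same way from $\sum_\sigma\int\langle\psi_{S\sigma}\psi_{S\sigma}^*\rangle\,dx=\int_S(\nu-n)$.
\end{proof}

For $\lambda>8$ we apply the lemma with $S=\{|p|\le\Lambda\}$ and $S'=\{\lambda/4\le|p|\le3\lambda\}$. This gives
\begin{equation}
y_\lambda\le C\eps^{-1}\Lambda^3\lambda^{-2}X_k\le C\eps^{-1}\lambda^{-1/5}X_k .\label{UV}
\end{equation}

Now let $\sqrt\alpha\le\lambda\le8$, so that $\Lambda=1$. We introduce the energies $E=2^j\alpha^2$, $j\ge0$, and the shells
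$$\Sigma_E=\big\{E/2<\big||p|-1\big|\le E\big\}\quad(j\ge1),\qquad\Sigma_{\alpha^2}=\big\{\big||p|-1\big|\le\alpha^2\big\}.$$
The numbers $x_E=E\int_{\Sigma_E}d$ satisfy
$$Y:=\sum_Ex_E\le2X_k+C\alpha^4\nu .$$
We write $\beta=\sum_E\beta_E$. Here $\beta_E$ contains the pairs $(p,p+\xi)$ whose two momenta are within distance $E$ of the unit sphere, at least one of them being in $\Sigma_E$. These pairs form two disjoint product sets $S\times S'$, and in each of them one factor is contained in $\Sigma_E$. For $|\xi|\le2\lambda$, only energies $E\le4\lambda$ contribute, and there are at most $CL$ of them.

Tile momentum space by cubes $\Box$ of side $\lambda$, and let $\beta_{E,\Box}$ be the part of $\beta_E$ with $p\in\Box$. For $|\xi|\le2\lambda$, the momentum $p+\xi$ then lies in the concentric cube $\Box^*$ of side $5\lambda$. The part of $\Box^*$ within distance $E$ of the unit sphere has volume at most $C\lambda^2E$. We apply Lemma~\ref{pair}, each time integrating over the factor contained in $\Sigma_E$. Since the cubes $\Box^*$ have bounded overlap, we obtain
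\begin{equation}
\sum_\Box\int_{|\xi|\le2\lambda}\|\beta_{E,\Box}(\xi)\|_\Gamma^2\,d\xi\le C\eps^{-1}\lambda^2x_E .\label{cubes}
\end{equation}

Few cubes contribute for a given $\xi$ with $\lambda/2\le|\xi|\le2\lambda$. Indeed, a contributing cube contains a point $p$ with
$$|2p\cdot\xi+\xi^2|=\big||p+\xi|^2-|p|^2\big|\le CE .$$
The cube thus lies within distance $C\lambda$ of the unit sphere, and within distance $C(E/\lambda+\lambda)$ of the plane $\xi^\perp$. This region has volume at most $C\lambda(E/\lambda+\lambda)$. Hence there are at most $C\lambda^{-2}(E/\lambda+\lambda)$ such cubes, and Schwarz's inequality and~\eqref{cubes} give
$$\int_{\lambda/2\le|\xi|\le2\lambda}\|\beta_E(\xi)\|_\Gamma^2\,d\xi\le C\eps^{-1}\Big(\frac E\lambda+\lambda\Big)x_E .$$
By the triangle inequality and Schwarz's inequality in $E$,
\begin{equation}
y_\lambda\le\frac C\eps\Big(\sum_{E\le4\lambda}\sqrt{(E/\lambda+\lambda)\,x_E}\Big)^2\le\frac C\eps\Big(\sum_{E\le4\lambda}\sqrt{E/\lambda}\;x_E+\lambda LY\Big).\label{IR}
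\end{equation}

In the sum defining ${\rm Corr}_2$, we use the weight $L$ for the first term of~\eqref{IR} and the weight $1+\lambda^{-1/2}$ for the second. Both sums over $\lambda\le8$ are geometric, and each is at most $CLY/\eps$. Adding~\eqref{UV} and restoring $k$, we conclude that
\begin{equation}
{\rm Corr}_2(k)\le\frac{CL}\alpha\Big(\frac{X_k}k+\alpha^4\nu_kk^4\Big).\label{C2}
\end{equation}

\subsection{Choice of the parameters}

Inserting \eqref{M}, \eqref{Dirac}, \eqref{C1} and~\eqref{C2} in~\eqref{start}, we arrive at
\begin{equation}
\Ei\ge-(\cD+C\alpha+C\eps^2)\,I-\frac{CL}\alpha X-\frac C{\eps^2\sqrt\alpha}\,G .\label{almost}
\end{equation}
Let $\kappa$ be at least a large constant times $L/\alpha$. By~\eqref{X}, the term with $X$ is then at most $\kappa(K+C\eps^2I+C\eps^{-2}G)$. We choose $\eps^2=\alpha/\kappa$ and replace $\alpha$ by a small constant times $\alpha$. This proves~\eqref{main}.

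For~\eqref{main2}, let $g=\sqrt{G/I}$. If the constant in the definition of $\delta$ is large enough, then $\delta\ge g>0$. For $g\le1$ this follows from~\eqref{X} with $\eps^2=g$, which also gives $X\le C\delta I$. For $g>1$ it follows from $K\ge-\cT I$.

When $\delta$ is below a small constant, we use~\eqref{almost} with $\eps^2=g$ and $\alpha=\sqrt{\delta\log(1/\delta)}$, and every error term is at most $C\alpha I$. For larger $\delta$, the bound~\eqref{main2} follows from~\eqref{LO}. Since $\delta\log(2+1/\delta)$ is increasing, one constant can be used throughout the statement. Theorem~\ref{T1} is proved.

\section{Connection with the uniform electron gas}\label{S3}

We now prove Theorem~\ref{T2}. Constants may depend on $q$ and $\kappa$, and further dependence is indicated by subscripts. We work with grand-canonical states, that is, mixtures of states with different particle numbers, and write $T=\int\tau$. Three known facts are needed.

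First, \eqref{LO} holds for grand-canonical states~\cite{LLS20}.

Second, for any function $0\le\chi\le1$ there is a localized grand-canonical state $\Gamma_\chi$~\cite{Lew}. Its one-particle density matrix is $\chi\gamma\chi$ and its pair density is $\chi(x)^2\chi(y)^2\rho^{(2)}(x,y)$.

Third, we use~\cite[Thm.~2]{LLS20} with $p=4$ and $\theta=1/2$. After scaling, it states that for every $\alpha>0$
\begin{equation}
\Big|\inf_{\rho_\Gamma=\rho}(\kappa T+\Ei)-\int\rho^{4/3}e(\kappa\rho^{1/3})\Big|\le\alpha\int(\rho+\rho^2)+C_\alpha\int\big(|\nabla\sqrt\rho|^2+|\nabla\sqrt\rho|^4\big),\label{LDA}
\end{equation}
where the infimum is over grand-canonical fermionic states.

For a symmetric kernel $W$, put $\cE[W]=\frac12\iint W(\rho^{(2)}-\rho\otimes\rho)$. If $W$ is positive semidefinite, then positivity of the variance gives
\begin{equation}
\cE[W]\ge-\frac12\int W(x,x)\rho(x)\,dx .\label{psd}
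\end{equation}
We will apply this to parts of the Coulomb potential removed in passing to
$$V_R(x)=\frac2{\sqrt\pi}\int_{1/R}^\infty e^{-t^2x^2}dt=\frac{\operatorname{erfc}(|x|/R)}{|x|}.$$

\subsection{Localization in balls}

Fix $0<\vartheta\le1$. Let $\omega$ be the sixth power of a smooth, non-negative, radially non-increasing function. We require $\omega=1$ for $|x|\le1$ and $\omega=0$ for $|x|\ge1+\vartheta$. Let $\omega_{\ell,z}=\omega((\cdot-z)/\ell)$, and let $\Gamma_{\ell,z}$ be the state localized with $\sqrt{\omega_{\ell,z}}$. We take $\ell=Rt/4$, where $t>0$ is random with density $\frac8{3\sqrt\pi}t^4e^{-t^2}$, and define
$$\Av F=\mathbb E_\ell\,\frac1{\ell^3\int\omega}\int F(\ell,z)\,dz .$$
The next lemma is a variant of the localization inequalities of Gregg~\cite{Gr} and of Graf and Schenker~\cite{GSch}.

\begin{lemma}\label{balls}
If $\rho\le1$, then $\cE[V_R]\ge\Av\Ei(\Gamma_{\ell,z})-C(\vartheta+R^{-1})\int\rho$.
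\end{lemma}

\begin{proof}
Write $\omega=\mathbb E_s\1_{B_s}$, where $B_s$ is the ball of radius $s\in[1,1+\vartheta]$. For independent $s,s'$, let $A$ be the shell between $B_s$ and $B_{s'}$. Then
$$\mathbb E_s\,\1_{B_s}\otimes\1_{B_s}=\omega\otimes\omega+\tfrac12\,\mathbb E_{s,s'}\,\1_A\otimes\1_A .$$
We dilate this identity by $\ell$, translate it by $z$, multiply by $|x-y|^{-1}$, and apply $\cE$ and $\Av$. The first term on the right becomes $\Av\Ei(\Gamma_{\ell,z})$. The second is at least $-C\vartheta\int\rho$, by~\eqref{LO} for the state localized in the shell.

To compute the left side, we use the formula for the overlap of two balls:
$$\frac{(\1_{B_r}*\1_{B_r})(x)}{|B_r|\,|x|}=\frac1{|x|}\Big(1-\frac{3|x|}{4r}+\frac{|x|^3}{16r^3}\Big)\1(|x|\le2r)=\frac1{|x|}-\Big(\frac{\1_{B_{2r}}}{|B_{2r}|}*\frac1{|\cdot|}\Big)(x).$$
The average of $\1_{B_t}/|B_t|$ over $t$ is the Gaussian $\pi^{-3/2}e^{-x^2}$. With $r=s\ell$, the last expression therefore averages to $V_{sR/2}$. So the left side is $\mathbb E_s(s^3\cE[V_{sR/2}])/\mathbb E_ss^3$. Since $V_R-V_{sR/2}$ is positive semidefinite and at most $C/R$ on the diagonal, \eqref{psd} concludes the proof.
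\end{proof}

\begin{lemma}\label{bounded}
For every $\alpha>0$ there are $C_\alpha$ and $R_\alpha$ such that, if $\rho\le1$ and $R\ge R_\alpha$,
\begin{equation}
\kappa T+\cE[V_R]\ge(e(\kappa)-\alpha)\int\rho-C_\alpha\int\big(\rho(1-\rho)+|\nabla\sqrt\rho|^2\big).\label{bdd}
\end{equation}
\end{lemma}

\begin{proof}
We first prove~\eqref{bdd} with $\Ei$ in place of $\cE[V_R]$. Average the state over translations with a radial probability density $\psi_r^2=r^{-3}\psi(\cdot/r)^2$, where $\psi\in C_c^\infty$ and $r\le1$. This changes neither $T$ nor the pair repulsion. The density becomes $\tilde\rho=\rho*\psi_r^2\le1$.

By Plancherel's formula, the direct energy changes by at most $Cr^2\int\rho^2$, and $\int(\rho^2-\tilde\rho^2)\le C\int|\nabla\rho|^2\le C\int|\nabla\sqrt\rho|^2$. By Schwarz's inequality,
$$|\nabla\sqrt{\tilde\rho}|\le C/r,\qquad\|\nabla\sqrt{\tilde\rho}\|_2\le\|\nabla\sqrt\rho\|_2 .$$
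The quartic term in~\eqref{LDA} for $\tilde\rho$ is thus bounded by $Cr^{-2}\int|\nabla\sqrt\rho|^2$. Since $e$ is continuous and bounded on $(0,\kappa]$, we also have
$$s^{1/3}e(\kappa s^{1/3})\ge e(\kappa)-\alpha-C_\alpha(1-s),\qquad 0<s\le1 .$$
The claim follows from~\eqref{LDA} with $r^2=\min(\alpha,1)$, after renaming $\alpha$.

We apply this claim to each $\Gamma_{\ell,z}$ and average. The averages of the kinetic energy and of $\int|\nabla\sqrt{\rho\omega_{\ell,z}}|^2$ exceed $T$ and $\int|\nabla\sqrt\rho|^2$, respectively, by $C_\vartheta R^{-2}\int\rho$. The average particle number is $\int\rho$, and
$$\Av\int\rho\omega_{\ell,z}(1-\rho\omega_{\ell,z})\le\int\rho(1-\rho)+C\vartheta\int\rho .$$
It remains to use Lemma~\ref{balls}, choosing first $\vartheta$ small and then $R$ large.
\end{proof}

\subsection{Lower bound for general densities}

Fix $\alpha\le1$ and $R\ge\max(R_\alpha,1/\alpha)$, and let $0<\eps<1/2$. For $j\in\mathbb Z$ and an offset $t_0\in[0,1]$, set
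$$a_j=\exp(\eps(j+t_0)),\qquad\Omega_j=\{a_{j-1}<\rho^{1/3}\le a_j\},\qquad\chi_j=\psi\big(\eps^{-1}\log(\rho^{1/3}/a_{j-1})\big).$$
Here $0\le\psi\le1$ is smooth, supported in $(0,1)$ and equal to $1$ on $[\eps,1-\eps]$. By averaging over $t_0$, we can choose it so that
\begin{equation}
\int\rho^{4/3}\Big(1-\sum_j\chi_j^2\Big)\le2\eps I .\label{gap}
\end{equation}
We also have $\sum_ja_j^2\|\nabla\chi_j\|_2^2\le C_\eps G$.

Let $a(x)=a_j$ on $\Omega_j$, and define
$$W(x,y)=V_{R/\min(a(x),a(y))}(x-y),\qquad W_0(x,y)=\sum_j\chi_j(x)^2\chi_j(y)^2\,V_{R/a_j}(x-y).$$
The kernel
$$\frac1{|x-y|}-W(x,y)=\frac2{\sqrt\pi}\int_0^\infty\1(Rt<a(x))\,\1(Rt<a(y))\,e^{-t^2|x-y|^2}dt$$
is positive semidefinite, and $W\ge W_0$ pointwise. By~\eqref{psd} and $\rho^{(2)}\ge0$,
\begin{equation}
\Ei\ge\cE[W_0]-\frac CRI-\frac12\iint(W-W_0)\,\rho\otimes\rho .\label{levels}
\end{equation}

By symmetry, it suffices to estimate the last integral for $y\in\Omega_j$ and $x=y+h\in\Omega_i$ with $i\le j$. In this region $W-W_0=V_{R/a_i}(h)\big(1-\chi_j(x)^2\chi_j(y)^2\big)$, and
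\begin{gather*}
\rho(x)V_{R/a_i}(h)\le C_R\Phi_j(h),\qquad\Phi_j(h):=\min\big(a_j^3|h|^{-1},|h|^{-4}\big),\\
1-\chi_j(x)^2\chi_j(y)^2\le2\big(1-\chi_j(y)^2\big)+\big|\chi_j(x)^2-\chi_j(y)^2\big| .
\end{gather*}
We have $\int\Phi_j=Ca_j$ and $\int|h|^{1/2}\Phi_j=Ca_j^{1/2}$. Furthermore,
$$\int_{\Omega_j}\big|\chi_j(y+h)^2-\chi_j(y)^2\big|\,dy\le\min\big(|\Omega_j|,\,2|\Omega_j|^{1/2}|h|\,\|\nabla\chi_j\|_2\big)\le C|\Omega_j|^{3/4}|h|^{1/2}\|\nabla\chi_j\|_2^{1/2}.$$
By~\eqref{gap} and Young's inequality, the last integral in~\eqref{levels} is therefore at most
$$C_R\eps I+C_R\sum_j\big(a_j^4|\Omega_j|\big)^{3/4}\big(a_j^2\|\nabla\chi_j\|_2^2\big)^{1/4}\le C_R\eps I+C_{R,\eps}G .$$

The state $\Gamma_{\chi_j}$ has density $\rho_j=\chi_j^2\rho\le a_j^3$ and kinetic energy
$$T_j=\int\big(\chi_j^2\tau+\chi_j\nabla\chi_j\cdot\nabla\rho+\rho|\nabla\chi_j|^2\big).$$
We dilate it by $a_j$, apply Lemma~\ref{bounded}, multiply by $a_j$ and sum over $j$. This gives
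$$\kappa\sum_j\frac{T_j}{a_j}+\cE[W_0]\ge(e(\kappa)-\alpha)\sum_ja_j\int\rho_j-C_\alpha\sum_j\int\Big(a_j\rho_j\Big(1-\frac{\rho_j}{a_j^3}\Big)+\frac{|\nabla\sqrt{\rho_j}|^2}{a_j}\Big).$$
Since $a_j\ge\rho^{1/3}$ on $\Omega_j$, we have $\sum_jT_j/a_j\le\int\tau\rho^{-1/3}+C_\eps G$. By~\eqref{gap}, the first sum on the right is $(1+O(\eps))I$ and the second is at most $C\eps I+C_\eps G$. We insert this in~\eqref{levels} and choose $\eps$ small, depending on $\alpha$ and $R$. The result is
$$\Ei+\kappa\int\tau\rho^{-1/3}\ge(e(\kappa)-C\alpha)\,I-C_\alpha G ,$$
which is~\eqref{sharp} after renaming $\alpha$.

\subsection{Optimality of the constant}

Suppose that, for some $e'$ and $C'$,
\begin{equation}
\Ei+\kappa\int\tau\rho^{-1/3}\ge e'I-C'G\label{hyp}
\end{equation}
holds for all $N$ and all $N$-particle states. We must show that $e'\le e(\kappa)$.

First, \eqref{hyp} extends to compactly supported grand-canonical states with at most $N$ particles. Indeed, complete each $n$-particle component with $N-n$ particles in fixed orbitals. Choose these as cubes of smooth functions, with disjoint compact supports that avoid the origin. When the orbitals are dilated by a factor $r\to\infty$, their contribution to every term of~\eqref{hyp} is $O(1/r)$.

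Next, \eqref{hyp} extends to any grand-canonical state with density $\omega_{\ell,z}$ for which the left side is finite. Replace the components with more than $N$ particles by the vacuum. Then mix in, with probability $s$, the one-particle state proportional to $\sqrt{\omega_{\ell,z}}$. The density is now at least a fixed multiple of $s\,\omega_{\ell,z}$. Using $|\nabla\sqrt\rho|^2\le\tau$, we can let $N\to\infty$ by dominated convergence, and then $s\to0$.

Now take a density $\rho\le1$ that equals $1$ on $B_M$ and vanishes outside $B_{M+1}$, with $|\nabla\sqrt\rho|\le1$. By~\eqref{LDA}, there are states $\Gamma$ of density $\rho$ with
$$\kappa T+\Ei\le(e(\kappa)+o(1))\,|B_M|\qquad(M\to\infty).$$
By~\eqref{LO}, they satisfy $T\le C|B_M|$.

If $|z|+2\ell\le M$, then $\Gamma_{\ell,z}$ has density $\omega_{\ell,z}$ and kinetic energy density $\omega_{\ell,z}\tau+|\nabla\sqrt{\omega_{\ell,z}}|^2$. In this case~\eqref{hyp} yields
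$$\Ei(\Gamma_{\ell,z})+\kappa\int\omega_{\ell,z}^{2/3}\,\tau\ge e'\ell^3\int\omega^{4/3}-C_{\vartheta}\,\ell .$$
The other values of $z$ for which $\Gamma_{\ell,z}$ is not the vacuum fill a volume at most $C(1+\ell)(M+\ell)^2$. For them we use~\eqref{LO}.

We now average. The ratios $\int\omega^{2/3}/\int\omega$ and $\int\omega^{4/3}/\int\omega$ are both $1+O(\vartheta)$, and $\Ei\ge\cE[V_R]-CR^{-1}\int\rho$ by~\eqref{psd}. Lemma~\ref{balls} therefore gives
$$\kappa T+\Ei\ge\big(e'-C(\vartheta+R^{-1})-C_\vartheta R^{-2}-o(1)\big)|B_M| ,$$
where the constants may depend on $e'$ and $C'$. Letting $M\to\infty$, then $R\to\infty$ and then $\vartheta\to0$, we obtain $e'\le e(\kappa)$. This completes the proof of Theorem~\ref{T2}.

\appendix
\section{Derivation of~\eqref{start}}\label{A}

For a bounded one-particle operator $B$, let $d\Gamma(B)=\sum_{j=1}^NB_j$. We have $\sum_\lambda f_\lambda*f_\lambda=1/|x|$ and $\sum_\lambda|f_\lambda*f_\lambda|\le C/|x|$. As in the approach of~\cite{Bach,GS}, which goes back to Fefferman and de la Llave~\cite{FL}, the indirect energy is thus a sum of variances:
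\begin{equation}
2\Ei=\sum_\lambda\int\Big(\|d\Gamma(f_{\lambda,z})\|_\Gamma^2-\int f_{\lambda,z}^2\,\rho\Big)dz .\label{var}
\end{equation}

We bound each variance from below by an uncertainty principle, in the spirit of~\cite{PS}. Let $A=A^*$ and $b$ be bounded operators, and let $0<\eta_*\le1$. Expanding $\|A-(b^*-b)\|_\Gamma^2\ge0$ gives
$$\|A\|_\Gamma^2\ge\langle[b-b^*,A]\rangle-\|b^*-b\|_\Gamma^2 .$$
We also have
$$\|b^*-b\|_\Gamma^2\le(1+\eta_*)\|b^*\|_\Gamma^2+(1+\eta_*^{-1})\|b\|_\Gamma^2,\qquad\|b^*\|_\Gamma^2=\|b\|_\Gamma^2+\langle[b,b^*]\rangle .$$
Take $A=d\Gamma(f)$ and $b=d\Gamma(B)$. Since $[B,B^*]\le BB^*$, we obtain
\begin{equation}
\|d\Gamma(f)\|_\Gamma^2\ge\Tr\Big(\big([B-B^*,f]-(1+\eta_*)BB^*\big)\gamma\Big)-\frac4{\eta_*}\|d\Gamma(B)\|_\Gamma^2 .\label{unc}
\end{equation}

Fix $\lambda$ and $z$, and write $f=f_{\lambda,z}$. We choose
$$B=\int_{\mathcal K}\chi_k\,PfQ\,\chi_k\,\frac{dk}k,\qquad\mathcal K=\{k\le\lambda/\sqrt\alpha:\ \theta_k(z)=1\},\qquad\eta_*=\inf_{\mathcal K}\eta .$$
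If $\mathcal K$ is empty we just use that the variance is non-negative. Otherwise $\int_{\mathcal K}dk/k\le4\eps$, and $\eta_*\le\eta\le C\eta_*$ on $\mathcal K$.

The functions $\chi_k$ commute with $f$, and $PfQ-QfP=[P,f]$. Hence
$$[B-B^*,f]=\int_{\mathcal K}\chi_k\,[[P,f],f]\,\chi_k\,\frac{dk}k .$$
By~\eqref{mom}, the map $J:u\mapsto(\chi_ku)_k$ is a contraction into the square-integrable families for the measure $dk/k$. We have $B=J^*\tilde BJ$, where $\tilde B$ acts as $\1_{\mathcal K}(k)PfQ$ on the component $k$. Therefore
$$BB^*\le J^*\tilde B\tilde B^*J=\int_{\mathcal K}\chi_k\,PfQfP\,\chi_k\,\frac{dk}k .$$
Using Schwarz's inequality in $k$ for the last term of~\eqref{unc}, we arrive at
$$\|d\Gamma(f)\|_\Gamma^2\ge\int_{\mathcal K}\Big\{\Tr\big([[P,f],f]\gamma_k\big)-(1+\eta)\Tr\big(PfQfP\gamma_k\big)-\frac{C\eps}\eta\big\|d\Gamma(\chi_kPfQ\chi_k)\big\|_\Gamma^2\Big\}\frac{dk}k .$$

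We integrate this over $z$ and remove the restriction $\theta_k(z)=1$. In the last two terms this only lowers the bound. In the first term it costs at most the contribution of $\lambda$ to ${\rm Corr}_1$.

The integrals over all $z$ are explicit. For a bounded Fourier multiplier $F$, the operator $\int f_{\lambda,z}Ff_{\lambda,z}\,dz$ is the multiplier $\int w_\lambda(\xi)F(p+\xi)\,d\xi$. Consequently $\int\big([[P,f],f]-(1+\eta)PfQfP\big)dz$ is the multiplier
$$\int w_\lambda(\xi)\big[(1-\eta)P(p)Q(p+\xi)-2Q(p)P(p+\xi)\big]d\xi .$$
By Plancherel's formula in $z$,
$$\int\big\|d\Gamma(\chi_kPf_{\lambda,z}Q\chi_k)\big\|_\Gamma^2\,dz=\int w_\lambda(\xi)\,\|\beta(\xi)\|_\Gamma^2\,d\xi .$$
Finally, the second term in~\eqref{var} integrates to
$$N\int w_\lambda=\Big(\int w_\lambda\Big)\int_0^\infty\frac{dk}k\int n_k(p)\,dp ,$$
which accounts for the $-1$ in $m_\lambda$.

We sum over a finite range of $\lambda$ and let this range grow. The main term converges by dominated convergence, thanks to~\eqref{msum} and $X<\infty$. The corrections converge monotonically. This proves~\eqref{start}.

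\begin{thebibliography}{99}
\bibitem{LO} E. H. Lieb and S. Oxford, Int. J. Quantum Chem. \textbf{19}, 427 (1981).
\bibitem{BBL} R. D. Benguria, G. A. Bley and M. Loss, Int. J. Quantum Chem. \textbf{112}, 1579 (2012).
\bibitem{LL} M. Lewin and E. H. Lieb, Phys. Rev. A \textbf{91}, 022507 (2015).
\bibitem{LLS22} M. Lewin, E. H. Lieb and R. Seiringer, Lett. Math. Phys. \textbf{112}, 92 (2022).
\bibitem{Pal} G. K. P\'alsson, \emph{The Lieb-Oxford constant lies below the ion-sphere value}, arXiv:2612.12980.
\bibitem{CP} C. Cotar and M. Petrache, arXiv:1707.07664.
\bibitem{LLS19} M. Lewin, E. H. Lieb and R. Seiringer, Phys. Rev. B \textbf{100}, 035127 (2019).
\bibitem{BD} V. Bach and L. Delle Site, \emph{On some open problems in many-electron theory}, arXiv:1406.4475.
\bibitem{Bach} V. Bach, Commun. Math. Phys. \textbf{147}, 527 (1992).
\bibitem{GS} G. M. Graf and J. P. Solovej, Rev. Math. Phys. \textbf{6}, 977 (1994).
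\bibitem{LLS18} M. Lewin, E. H. Lieb and R. Seiringer, J. \'Ec. polytech. Math. \textbf{5}, 79 (2018).
\bibitem{LLS20} M. Lewin, E. H. Lieb and R. Seiringer, Pure Appl. Anal. \textbf{2}, 35 (2020), arXiv:1903.04046.
\bibitem{LN} E. H. Lieb and H. Narnhofer, J. Stat. Phys. \textbf{12}, 291 (1975).
\bibitem{Cs} M. A. Csirik, \emph{Equality of the Jellium and the uniform electron gas energies}, arXiv:2610.20910.
\bibitem{CMZ} Y. Chen, Y. Ma and Z. Zhao, \emph{The Gell-Mann--Brueckner formula through constant order for Coulomb jellium in the thermodynamic limit}, arXiv:2612.34140.
\bibitem{HO} M. Hoffmann-Ostenhof and T. Hoffmann-Ostenhof, Phys. Rev. A \textbf{16}, 1782 (1977).
\bibitem{SS} R. Seiringer and J. P. Solovej, J. Funct. Anal. \textbf{285}, 110129 (2023).
\bibitem{HPR} C. Hainzl, M. Porta and F. Rexze, Commun. Math. Phys. \textbf{374}, 485 (2020).
\bibitem{BNPSS} N. Benedikter, P. T. Nam, M. Porta, B. Schlein and R. Seiringer, Commun. Math. Phys. \textbf{374}, 2097 (2020).
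\bibitem{Lew} M. Lewin, J. Funct. Anal. \textbf{260}, 3535 (2011).
\bibitem{Gr} J. N. Gregg, Commun. Math. Phys. \textbf{123}, 255 (1989).
\bibitem{GSch} G. M. Graf and D. Schenker, Commun. Math. Phys. \textbf{174}, 215 (1995).
\bibitem{FL} C. Fefferman and R. de la Llave, Rev. Mat. Iberoam. \textbf{2}, 119 (1986).
\bibitem{PS} L. Pitaevskii and S. Stringari, J. Low Temp. Phys. \textbf{85}, 377 (1991).
\end{thebibliography}

\end{document}
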